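\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\td}{\operatorname{td}}

\begin{document}

\title{Reconstructing places from morphisms of multiplicative groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field and let $F'/k'$ be any field extension with $k'$ algebraically closed in $F'$. We determine all group morphisms $F^\times\to (F'^\times/k'^\times)\otimes\Q$ which send $x$ and $1-x$ to algebraically dependent elements for every $x$. Apart from an explicit degenerate family, they are the rational powers of places. This extends the reconstruction theorem of Cadoret and Pirutka from isomorphisms to arbitrary morphisms, and removes all its assumptions on the fields. As an application, we describe all morphisms of rational Milnor K-rings whose target field has positive characteristic. We also show that an embedding of rational Milnor K-rings of finitely generated fields which is non-zero in degree $2$ is a rational multiple of a field embedding.
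\end{abstract}

\maketitle

\section{Introduction}

\noindent Field embeddings and, more generally, places give rise to morphisms of multiplicative groups which are compatible with algebraic dependence and with Milnor K-theory. We are concerned with the converse.

\begin{ques}\label{Q}
Which morphisms between the multiplicative groups of two fields are compatible with algebraic dependence?
\end{ques}

\noindent Cadoret and Pirutka \cite[Thm. 4]{CP} treated isomorphisms $F^\times/k^\times\to F'^\times/k'^\times$, for function fields of transcendence degree $\geq 2$ over perfect fields of the same characteristic. Up to sign, those which preserve algebraic dependence come from field isomorphisms. Theorem \ref{Main} below answers Question \ref{Q} for all fields and all morphisms, and it only uses the dependence between $x$ and $1-x$. In Section \ref{Milnor} we apply it to morphisms of Milnor K-rings (Theorem \ref{KT}).

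\subsection{Main result}
Call a field extension $F/k$ \emph{relatively closed} if $k$ is algebraically closed in $F$. The group $F^\times/k^\times$ is then torsion-free, so it embeds into the $\Q$-vector space
$$V(F/k):=(F^\times/k^\times)\otimes\Q,$$
which we write multiplicatively. Every non-zero element $z$ of the perfect closure $F^i$ has a class $[z]\in V(F/k)$. For $S\subset V(F/k)$, let $\td(S)$ be the transcendence degree over $k$ of the field generated by those $z\in F^\times$ whose class is a rational power of an element of $S$.

\begin{defi}
Let $F$ be a field and let $F'/k'$ be relatively closed. A group morphism $\psi:F^\times\to V(F'/k')$ is a \emph{Steinberg morphism} if $\td(\psi(x),\psi(1-x))\leq 1$ for every $x\in F\setminus\{0,1\}$.
\end{defi}

\noindent Valuations are taken up to equivalence and may be trivial. We write $\cO_v$, $\m_v$, $Fv$ for the valuation ring, maximal ideal and residue field of a valuation $v$ of $F$. A number $r\in\Q^\times$ is \emph{admissible} if its numerator and denominator are non-zero in $F'$.

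\begin{theo}\label{Main}
Let $F$ be a field and let $F'/k'$ be a relatively closed extension. A group morphism $\psi:F^\times\to V(F'/k')$ is a Steinberg morphism if and only if one of the following holds.
\begin{itemize}
\item[(a)] There are a valuation $v$ of $F$, an admissible $r\in\Q^\times$ and a field embedding $\sigma:Fv\to F'^i$, whose image contains two elements algebraically independent over $k'$, such that
$$\psi(u)=[\sigma(u \bmod \m_v)]^r\quad\text{for every }u\in\cO_v^\times.$$
\item[(b)] There is a valuation $v$ of $F$ such that $\psi(1+\m_v)=1$ and $\td(\psi(\cO_v^\times))\leq 1$.
\end{itemize}
The two cases exclude each other, and in case (a) the triple $(v,r,\sigma)$ is unique.
\end{theo}

\noindent In particular, nothing constrains the extension of $\psi$ from $\cO_v^\times$ to $F^\times$, and case (b) cannot be narrowed.

Following \cite{CP}, we say that a group morphism $\psi$ from $F^\times/k^\times$ or $V(F/k)$ to $V(F'/k')$ \emph{preserves algebraic dependence} if $\td(\psi(a),\psi(b))=\td(a,b)$ for all $a,b$.

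\begin{coro}\label{Emb}
Let $\psi:F^\times\to V(F'/k')$ be a Steinberg morphism with $\td(\psi(F^\times))\geq2$, whose kernel is $k^\times$ for a subfield $k\subset F$. Then $\psi=[\sigma]^r$ for a unique field embedding $\sigma:F\to F'^i$ and a unique admissible $r$. In particular, if $F/k$ is relatively closed of transcendence degree $\geq 2$, every morphism $F^\times/k^\times\to V(F'/k')$ which preserves algebraic dependence has this form.
\end{coro}

\begin{coro}\label{Iso}
Let $F/k$, $F'/k'$ be relatively closed extensions of transcendence degree $\geq 2$.
\begin{itemize}
\item[(i)] Every isomorphism $V(F/k)\to V(F'/k')$ which preserves algebraic dependence is equal to $[\sigma]^r$ for a unique admissible $r$ and a unique field isomorphism $\sigma:F^i\to F'^i$ with $\sigma(k^i)=k'^i$.
\item[(ii)] If both extensions are finitely generated, every isomorphism $F^\times/k^\times\to F'^\times/k'^\times$ which preserves algebraic dependence is equal to $[\sigma]^{\pm1}$ for a unique sign and a unique field isomorphism $\sigma:F\to F'$ with $\sigma(k)=k'$.
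\end{itemize}
\end{coro}

\subsection{Comparison with existing results}
The main theorem of \cite{CP} is Corollary \ref{Iso} (ii) for perfect fields $k,k'$ of the same characteristic. Earlier, Bogomolov and Tschinkel had treated injective morphisms for function fields, and some fields close to them, over algebraically closed fields of characteristic $0$ \cite[Thms. 2, 4]{BTM}. For function fields over algebraic closures of finite fields, they showed that non-injective morphisms come from valuations \cite[Thm. 11]{BTG}. Their statement is the model for case (a).

The closest result for arbitrary fields is due to Bogomolov, Rovinsky and Tschinkel \cite[Thm. 2]{BRT}. They consider morphisms which send all dependent pairs to dependent pairs, under a technical assumption (AD) which holds when $F$ has positive characteristic. They conclude that the morphism factors through the quotient by a subfield, or through a residue field, or both. Theorem \ref{Main} needs no such assumption, gives a necessary and sufficient condition, and produces a field morphism.

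On the K-theoretic side, Topaz \cite{Topaz} proved that the rational Milnor K-ring determines the perfect closure of a field of absolute transcendence degree $\geq 5$. He also proved that the Milnor K-ring determines a finitely generated field of absolute transcendence degree $\geq2$. The preprints \cite{O1,O2} reconstruct function fields over algebraically closed fields from Milnor K-theory modulo a prime. All these results concern isomorphisms. We do not consider finite coefficients.

\subsection{Strategy of proof}
Theorem \ref{Main} is proved in Section \ref{Proof}. As in \cite{BTM,CP}, we study the images of $x$, $1-x$, $y$, $1-y$, $x-y$ when $\psi(x)$ and $\psi(y)$ are algebraically independent. The arguments there rely on primitive or regular elements, which need not exist here, and end with the fundamental theorem of projective geometry. We use neither.

Call $y$ \emph{curved} if $\psi(y),\psi(1-y)$ are multiplicatively independent. The place is then given by a formula, which can be written informally as
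$$\theta(y)=\frac{d\log\psi(1-y)}{d\log\psi(1-y)-d\log\psi(y)}.$$
This is the logarithmic Gauss map, in the sense of \cite{Kapranov}, of the plane curve traced out by $\psi(y)$ and $\psi(1-y)$. The use of logarithmic derivatives in this problem goes back to Rovinsky (see \cite[Prop. 9]{BTIntro} and \cite{CP}). The new point is that we never integrate a differential equation, which in characteristic $p$ would introduce unknown $p$-th powers. Instead, a first-order expansion at a zero or a pole of $\psi(x)$ shows directly that $\theta(y)$ is a rational power of $\psi(y)$ (Lemma \ref{Key}).

If two curved elements have algebraically independent images, $\theta$ extends to a place and we obtain (a). Otherwise, (b) follows from two known lemmas on rigid elements, for which Section \ref{Rigid} gives short proofs. The application to finitely generated fields of characteristic $0$ needs one more idea, carried out in Section \ref{Arith}: in an ultrapower of $\overline\Q$, the growth of heights provides the missing transcendence degree.

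\section{Morphisms of Milnor K-rings}\label{Milnor}

\noindent Let $F,F'$ be fields and let $L$ be an algebraic closure of $F'$. In this section $l\subset L$ is the algebraic closure of the prime field, $k':=l\cap F'$, and $\mu\subset L^\times$ is the group of roots of unity. Write $K^M_*(-)_\Q:=K_*^M(-)\otimes\Q$, and note that $K_*^M(F')_\Q=K_*^M(F'^i)_\Q$.

A morphism of graded rings $\Psi:K_*^M(F)_\Q\to K_*^M(F')_\Q$ is the same thing as a group morphism
$$\phi:F^\times\to F'^\times\otimes\Q\subset L^\times/\mu$$
such that $\{\phi(x),\phi(1-x)\}=0$ in $K_2^M(F')_\Q$ for all $x\neq0,1$. Let $\psi:F^\times\to V(F'/k')$ be the reduction of $\phi$.

\subsection{Some observations on symbols}
We shall use that $K_2$ of a global field is torsion (\cite{BassTate} for function fields, \cite{Garland} for number fields), and the following standard facts.

\begin{lemm}\label{Tame}
Let $A,B\in L^\times/\mu$ satisfy $\{A,B\}=0$ in $K_2^M(L)_\Q$.
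\begin{itemize}
\item[(i)] If $w$ is a valuation of $L$ with $(w(A),w(B))\neq(0,0)$, then $A,B$ are linearly dependent in the $\Q$-vector space $L^\times/\mu(1+\m_w)$.
\item[(ii)] $A$ and $B$ are algebraically dependent over $l$.
\item[(iii)] If $1\neq A\in l^\times/\mu$, then $B\in l^\times/\mu$.
\end{itemize}
\end{lemm}

\begin{proof}
For $z\in L\setminus\{0,1\}$, either $z$ and $1-z$ are both $w$-units, or one of $z$, $1-z$, $(1-z)/z$ lies in $\pm(1+\m_w)$. Let $\alpha$ be a linear form on the value group of $w$ and $\beta$ a linear form on $L^\times/\mu(1+\m_w)$. Then $(\alpha\circ w)\wedge\beta$ vanishes on every pair $(z,1-z)$, hence on $(A,B)$. This gives (i). If (ii) or (iii) failed, we would have $A\neq1$ and a valuation $w$ trivial on $l(A)$ with $w(B)\neq0$, contradicting (i).
\end{proof}

\noindent By (ii), $\psi$ is always a Steinberg morphism.

\subsection{Reconstructing places and embeddings}

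\begin{theo}\label{KT}
Let $F,F'$ be fields.
\begin{itemize}
\item[(i)] If $F'$ has positive characteristic, $\Psi\mapsto\psi$ is a bijection from the graded ring morphisms $K_*^M(F)_\Q\to K_*^M(F')_\Q$ onto the group morphisms which satisfy (a) or (b) of Theorem \ref{Main}.
\item[(ii)] Assume that $F'$ has positive characteristic or is finitely generated. Let $\Psi:K_*^M(F)_\Q\to K_*^M(F')_\Q$ be a graded ring morphism which is injective in degree $1$ and non-zero in degree $2$. Then there are a unique field embedding $\sigma:F\to F'^i$ and a unique admissible $r$ such that $\Psi=r^n\sigma_*$ in each degree $n$.
\end{itemize}
\end{theo}

\noindent One case of (ii) is postponed to Section \ref{Arith}.

\begin{prop}\label{One}
Let $F'$ be finitely generated over $\Q$. If $\Psi$ is injective in degree $1$ and $\td(\psi(F^\times))=1$, then $\psi=[\sigma]^r$ for a field embedding $\sigma:F\to F'$ and some $r\in\Q^\times$.
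\end{prop}

\begin{proof}[Proof of Theorem \ref{KT}]
(i) Here $k'^\times$ is torsion, so $\phi=\psi$. Two algebraically dependent elements of $F'^\times$ lie in a finite or global subfield, so their symbol is torsion. Thus every Steinberg morphism comes from some $\Psi$, and Theorem \ref{Main} applies.

(ii) The kernel of $\phi$ consists of the roots of unity of $F$. By Lemma \ref{Tame} (iii),
\begin{equation}\label{const}
\text{if $y\in F^\times$ is not a root of unity and $\psi(y)=1$, then $\psi(1-y)=1$.}
\end{equation}
Since $\Psi$ is non-zero in degree $2$, we have $\td(\psi(F^\times))\geq1$, and even $\td(\psi(F^\times))\geq2$ if $F'$ has positive characteristic.

We claim that $\psi=[\sigma]^r$ for an embedding $\sigma:F\to F'^i$ and an admissible $r$. By Proposition \ref{One} we may assume $\td(\psi(F^\times))\geq2$. It is then enough to show that the valuation $v$ given by Theorem \ref{Main} is trivial. Suppose it is not. Put $I:=q\m_v$ if $v$ has mixed characteristic $(0,q)$, and $I:=\m_v$ otherwise. The group $1+I$ is torsion-free, since a root of unity of prime order $n$ in $1+I$ would give $0\neq n\in I$. As $\psi(1+I)=1$, (\ref{const}) shows that $\psi$ is trivial on $I\setminus\{0\}$. This set generates $F^\times$, a contradiction.

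Hence $\phi(x)=\sigma(x)^r\chi(x)$ for a group morphism $\chi:F^\times\to l^\times/\mu$. If $\psi(x)\neq1$, choose a valuation $w$ of $L$ trivial on $l$ with $w(1-\sigma(x))>0$. Lemma \ref{Tame} (i), applied to $\phi(x)$ and $\phi(1-x)$, gives $\chi(x)=1$. Such elements $x$ generate $F^\times$, so $\chi=1$. Finally, Lemma \ref{Coord} below shows that $\psi$ determines $\sigma(x)$ for these $x$. Therefore $\sigma$ and $r$ are unique.
\end{proof}

\begin{rema}
Both assumptions on $\Psi$ in (ii) are needed. First, every linear automorphism of $\Q^\times\otimes\Q$ extends to $K_*^M(\Q)_\Q$. Next, let $(f,g):F^\times\twoheadrightarrow\Z^2$ be a valuation and let $h:F^\times\to\Q$ be any morphism. Since $\{t,1\pm t\}$ is torsion, $\phi=t^h(1-t)^f(1+t)^g$ defines a morphism to $K_*^M(\Q(t))_\Q$. It is non-zero in degree $2$ and has finite rank in degree $1$.

Finite generation is only used in Step 1 of the proof of Proposition \ref{One}. We do not know whether it can be dropped from (ii).
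\end{rema}

\section{Proof of Theorem \ref{Main}}\label{Proof}

\noindent Assume first that (a) or (b) holds. In both cases $\psi(1+\m_v)=1$. If $x$ and $1-x$ are both units, their images are algebraically dependent. Otherwise one of $\psi(x)$, $\psi(1-x)$, $\psi(1-x)/\psi(x)$ is trivial. So $\psi$ is a Steinberg morphism. From now on we fix an arbitrary Steinberg morphism $\psi$.

\subsection{Notation}
Let $L$ be an algebraic closure of $F'$ and let $l\subset L$ be the algebraic closure of $k'$. Then $V:=L^\times/l^\times$ is a $\Q$-vector space containing $V(F'/k')$. Note that $\psi(-1)=1$.

A \emph{curve field} is an algebraically closed field $E$ with $l\subset E\subset L$, of transcendence degree $1$ over $l$. Two distinct curve fields meet in $l$. For $X\in V$ we write $X\in E$ instead of $X\in E^\times/l^\times$. If $\psi(x)\neq1$, let $E_x$ be the curve field containing $\psi(x)$. We write $x\perp y$ if $\td(\psi(x),\psi(y))=2$. In that case $E_x,E_y,E_{x/y}$ are pairwise distinct, and we put
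$$X=\psi(x),\quad X'=\psi(1-x),\quad Y=\psi(y),\quad Y'=\psi(1-y),\quad Z=\psi(x-y).$$
The Steinberg condition for $x$, $y$, $x/y$ and $(1-x)/(1-y)$ reads
\begin{equation}\label{five}
X'\in E_x,\qquad Y'\in E_y,\qquad Z/Y\in E_{x/y},\qquad \td(X'/Y',Z/Y')\leq1.
\end{equation}

\begin{defi}
An element $x\in F\setminus\{0,1\}$ is \emph{curved} if $\psi(x)$ and $\psi(1-x)$ are linearly independent in $V$. It is \emph{rigid} if $\psi(1-x)\in\{1,\psi(x)\}$.
\end{defi}

\noindent If $x$ is curved, then $1-x$ and $1/x$ are curved, and they have the same curve field as $x$.

\subsection{Recollection on valuations}
Let $w$ be a valuation of $L$ which is trivial on $l$. The quotient $V_w:=L^\times/l^\times(1+\m_w)$ of $V$ is an extension of the value group by $Lw^\times/l^\times$, so it is a $\Q$-vector space. Let $E$ be a curve field.
\begin{itemize}
\item If $w$ is trivial on $E$, then $E^\times/l^\times$ injects into $V_w$.
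\item Otherwise $w|_E$ has residue field $l$ and value group $\simeq\Q$. So the image of $E^\times$ in $V_w$ is a line on which $w$ is injective.
\end{itemize}
If $E_1\neq E_2$ are curve fields, every valuation of $E_1$ trivial on $l$ extends to a valuation of $L$ trivial on $E_2$. Indeed, take the Gauss extension to $E_1(t)$ for some $t\in E_2\setminus l$, and extend it arbitrarily.

\subsection{Propagating curved elements}

\begin{lemm}\label{Lead}
Let $y$ be curved and $x\perp y$. Let $w$ be a valuation of $L$ trivial on $E_y$ with $w(X)\neq0$. Then, in $V_w$, either $(X',Z)=(1,Y)$ or $(X',Z)=(X,X)$.
\end{lemm}

\begin{proof}
The elements $X,Y,Y'$ are linearly independent in $V_w$. As $w$ is non-trivial on $E_x$ and on $E_{x/y}$, we have $X'=X^b$ and $Z=Y(X/Y)^c$ in $V_w$, with $b,c\in\Q$. If $b=c=0$ we are in the first case. Otherwise, by (\ref{five}), $X'/Y'$ and $Z/Y'$ lie in a curve field on which $w$ is non-trivial. Their images $X^bY'^{-1}$ and $X^cY^{1-c}Y'^{-1}$ are then linearly dependent, which forces $b=c=1$.
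\end{proof}

\begin{coro}\label{Dich}
Let $y$ be curved and $x\perp y$. Then $x$ is curved or rigid. If $x$ is curved, so is $x/y$.
\end{coro}

\begin{proof}
If $x$ is not curved, then $X'=X^b$ in $V$, and Lemma \ref{Lead} gives $b\in\{0,1\}$. Suppose now that $x$ is curved and $x/y$ is not. Since $x/y\perp y$, the element $x/y$ is rigid, that is, $Z\in\{X,Y\}$. By symmetry we may assume $Z=Y$. As $1\neq Y/Y'\in E_y$, (\ref{five}) gives $X'\in E_x\cap E_y$. So $X'=1$, a contradiction.
\end{proof}

\subsection{Recovering coordinates from the logarithmic Gauss map}
Let $y$ be curved. Choose representatives of $\psi(y),\psi(1-y)$ in $E_y^\times$, again denoted by $Y,Y'$. Up to a scalar, there is a unique irreducible homogeneous $H\in l[T_0,T_1,T_2]$ with $H(1,Y,Y')=0$. Put
$$h_j:=\Big(T_j\frac{\partial H}{\partial T_j}\Big)(1,Y,Y')\in E_y,\qquad j=0,1,2.$$
Since $l$ is algebraically closed, the curve $H=0$ is smooth at its generic point, so the $h_j$ are not all zero. Euler's formula gives $h_0+h_1+h_2=0$. Hence we can define
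$$\theta(y):=-h_1/h_0\in E_y\cup\{\infty\}.$$
It depends only on the pair $(\psi(y),\psi(1-y))$, and not on the representatives. Replacing $y$ with $1-y$ exchanges $T_1$ and $T_2$, and replacing $y$ with $1/y$ exchanges $T_0$ and $T_1$. Therefore
\begin{equation}\label{S3}
\theta(1-y)=1-\theta(y),\qquad\theta(1/y)=1/\theta(y).
\end{equation}

\begin{lemm}\label{Coord}
Let $y\in F\setminus\{0,1\}$, $\eta\in L\setminus l$ and $r\in\Q^\times$ satisfy $\psi(y)=[\eta]^r$ and $\psi(1-y)=[1-\eta]^r$. Then $y$ is curved and $\eta\in F'^i$. If $r$ is admissible, then $\eta=\theta(y)$.
\end{lemm}

\begin{proof}
The first assertion is clear. An automorphism $g$ of $L/F'$ preserves $l$ and fixes $V(F'/k')$ pointwise. So $g\eta=c\eta$ and $1-g\eta=c'(1-\eta)$ with $c,c'\in l^\times$. This gives $c=c'=1$, whence $\eta\in F'^i$.

If $r$ is admissible, $Y$ and $Y'$ are separable over $l(\eta)$. Applying $d/d\eta$ to $H(1,Y,Y')=0$ gives $rh_1/\eta=rh_2/(1-\eta)$. Thus $(h_0:h_1:h_2)=(-1:\eta:1-\eta)$.
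\end{proof}

\begin{lemm}\label{Key}
Let $x$ be curved. There is $s\in\Q^\times$ such that every curved $y\perp x$ satisfies $\theta(y)\in L^\times$ and $[\theta(y)]=\psi(y)^s$.
\end{lemm}

\begin{proof}
We may assume that some curved $y\perp x$ exists. Fix a valuation $P$ of $E_x$, trivial on $l$, with $P(X)\neq0$. By Lemma \ref{Lead}, $P(X')\in\{0,P(X)\}$. Replacing $x$ with $1/x$ changes $(X,X')$ into $(1/X,X'/X)$, so we may assume $P(X')=0$. Then $X'=[1+\epsilon]$ with $0\neq\epsilon\in E_x$ and $P(\epsilon)>0$. Put
$$s:=P(\epsilon)/P(X)\in\Q^\times.$$

Let $y\perp x$ be any curved element. Extend $P$ to a valuation $w$ of $L$ trivial on $E_y$. We are in the first case of Lemma \ref{Lead}, so $Z/Y=[1+\delta]$ with $\delta\in E_{x/y}$ and $w(\delta)>0$. Choose representatives $Y,Y'\in E_y^\times$. By the last condition in (\ref{five}), there is an irreducible homogeneous $H\in l[T_0,T_1,T_2]$ such that
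$$H(1+\epsilon,\,Y(1+\delta),\,Y')=0.$$
Expand the left-hand side as a polynomial in $\epsilon,\delta$ with coefficients in $E_y$, and recall that $w$ is trivial on $E_y$. The constant term $H(1,Y,Y')$ lies in $\m_w$, so it vanishes. Thus $H$ is the polynomial which defines $\theta(y)$, and the linear term satisfies
$$w(h_0\epsilon+h_1\delta)\geq2\min(w(\epsilon),w(\delta)).$$

Assume $\theta(y)\neq0,\infty$. Then $h_0,h_1$ are $w$-units. Hence $w(\delta)=w(\epsilon)=s\,w(X)$, and $\theta(y)=\epsilon/\delta$ in $V_w$. Since $\epsilon\in E_x$ and $\delta\in E_{x/y}$, we have $\epsilon=X^s$ and $\delta=(X/Y)^s$ in $V_w$. So $\theta(y)=Y^s$ in $V_w$. Both sides lie in $E_y$, so this equality holds in $V$.

It remains to exclude the values $0$ and $\infty$. What we have just proved shows that $\theta(y)\neq1$ for every curved $y\perp x$. Apply this to $1-y$ and to $1-1/y$, and use (\ref{S3}).
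\end{proof}

\begin{prop}\label{Gen}
Assume that there are curved elements $x_1\perp x_2$.
\begin{itemize}
\item[(i)] There is $s\in\Q^\times$ such that $\theta(y)\in L^\times$ and $[\theta(y)]=\psi(y)^s$ for every curved $y$.
\item[(ii)] If $x\perp y$ are curved and $*$ is one of the four arithmetic operations, then $x*y$ is curved and $\theta(x*y)=\theta(x)*\theta(y)$.
\item[(iii)] If $z$ is curved, then $-z$ is curved and $\theta(-z)=-\theta(z)$.
\end{itemize}
\end{prop}

\begin{proof}
By Corollary \ref{Dich}, $x_1/x_2$ is curved. The exponents which Lemma \ref{Key} attaches to $x_1$ and to $x_2$ both apply to $x_1/x_2$, so they agree. Every curved $y$ satisfies $y\perp x_1$ or $y\perp x_2$. This proves (i). In particular, for curved $x,y$, we have $x\perp y$ if and only if $\theta(x),\theta(y)$ are algebraically independent over $l$.

Let $x\perp y$ be curved, and put $\xi=\theta(x)$, $\eta=\theta(y)$. The elements $x/y$ and $(1-x)/(1-y)$ are curved. By (i), there are $c,c'\in l^\times$ with
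$$\theta\Big(\frac xy\Big)=c\,\frac\xi\eta,\qquad\theta\Big(\frac{1-x}{1-y}\Big)=c'\,\frac{1-\xi}{1-\eta}.$$
Using (i) and (\ref{S3}), we can compute $\psi(x-y)^s$ in two ways:
\begin{equation}\label{two}
[\eta-c\xi]=\psi(x-y)^s=[(1-\eta)-c'(1-\xi)].
\end{equation}
As $1,\xi,\eta$ are linearly independent over $l$, we get $c'=1$ and then $c=1$. This proves (ii) for quotients. It follows for products by (\ref{S3}), and for differences by writing $x-y=x(1-y/x)$.

Given a curved $z$, choose a curved $x\perp z$. Then $x-z$ is curved with $\theta(x-z)=\theta(x)-\theta(z)$, so $(x-z)\perp x$. Writing $-z=(x-z)-x$ gives (iii). Finally $x+y=x-(-y)$.
\end{proof}

\subsection{Constructing the place}\label{Place}
In this subsection we assume that there are curved elements $x_1\perp x_2$, and we prove that (a) holds.

\begin{lemm}\label{Chunk}
Let $*$ be addition or multiplication. Let $y_1,\dots,y_n$ be curved, and assume that $\eta:=\theta(y_1)*\cdots*\theta(y_n)$ is not in $l$. Then $y:=y_1*\cdots*y_n$ is curved and $\theta(y)=\eta$.
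\end{lemm}

\begin{proof}
We argue by induction on $n$. If $y_i\perp y_j$ for some $i,j$, replace these two terms with $y_i*y_j$, using Proposition \ref{Gen} (ii). Otherwise all the $\theta(y_j)$ lie in one curve field $E$. Choose a curved $z$ with $\zeta:=\theta(z)\notin E$. None of the elements $\zeta*\theta(y_1)*\cdots*\theta(y_j)$ lies in $E$. So $n$ applications of Proposition \ref{Gen} (ii) show that $z*y$ is curved, with $\theta(z*y)=\zeta*\eta$. Since $\eta\in E\setminus l$, we have $(z*y)\perp z$. Now subtract $z$, or divide by $z$.
\end{proof}

Let $R\subset F\times L$ be the set of finite sums of products of pairs $(y,\theta(y))$ with $y$ curved. It is a subring, by (\ref{S3}) and Proposition \ref{Gen} (iii). Suppose that $(0,\alpha)\in R$ with $\alpha\neq0$. Write $(0,\alpha)=\sum_j(a_j,\alpha_j)$, where each term is such a product, and fix a curved $z$. For large $n$, none of $\theta(z)^n\alpha$, $\theta(z)^n\alpha_j$ lies in $l$. By Lemma \ref{Chunk} for products, $z^na_j$ is curved and $\theta(z^na_j)=\theta(z)^n\alpha_j$. By Lemma \ref{Chunk} for sums, $0=\sum_j z^na_j$ is curved, which is absurd.

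So $R$ is the graph of a ring morphism from a subring of $F$ to $L$. By Chevalley's extension theorem, this morphism extends to a ring morphism $\sigma:\cO_v\to L$ with kernel $\m_v$, for some valuation $v$ of $F$. Every curved $y$ is a $v$-unit, and $\sigma(y)=\theta(y)$.

\begin{lemm}\label{Units}
Every $u\in\cO_v^\times$ with $\psi(u)\neq1$ is curved.
\end{lemm}

\begin{proof}
There is a curved $x\perp u$. If $u$ is not curved, it is rigid by Corollary \ref{Dich}. Replacing $u$ with $1/u$ if necessary, we may assume $\psi(1-u)=1$. Now (\ref{five}) with $y=u$ gives $\td(X',Z)\leq1$, so $Z/X\in E_x\cap E_{x/u}$. In other words,
$$\psi(x-u)=\psi(x)\quad\text{for every curved }x\perp u.$$
The element $x-1$ is also curved, with $(x-1)\perp u$, so $\psi(1-(x-u))=\psi(1-x)$ as well. Hence $x-u$ is curved and $\theta(x-u)=\theta(x)$. This gives $\sigma(u)=0$, a contradiction.
\end{proof}

If $u\in\cO_v^\times$ has $\psi(u)=1$ and $x$ is curved, then $ux$ is curved by Lemma \ref{Units}. So the curved elements generate $\cO_v^\times$. By Proposition \ref{Gen} (i), $\psi=[\sigma]^{r}$ on $\cO_v^\times$ with $r=1/s$. By Lemma \ref{Coord}, $\sigma$ takes its values in $F'^i$. The elements $\sigma(x_1),\sigma(x_2)$ are algebraically independent over $k'$. In positive characteristic, composing $\sigma$ with a suitable integer power of Frobenius makes $r$ admissible. Thus (a) holds.

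\subsection{End of the proof of Theorem \ref{Main}}
Assume now that there is no pair of curved elements $x_1\perp x_2$. We claim that there is a subspace $W\subset V$ with $\td(W)\leq1$ such that every $x$ with $\psi(x)\notin W$ is rigid. If some $y$ is curved, take $W=E_y^\times/l^\times$ and use Corollary \ref{Dich}. If no element is curved, Lemma \ref{Flat} below shows that the images of the non-rigid elements span a subspace $W$ of dimension $\leq1$. This proves the claim, and Lemma \ref{Val} below gives (b).

It remains to prove the last sentence of the theorem. In both cases (a) and (b), every curved element is a $v$-unit. So in case (b) there is no pair of curved elements $x_1\perp x_2$. In case (a), Lemma \ref{Coord} shows that the curved elements are exactly the $u\in\cO_v^\times$ with $\psi(u)\neq1$, so such a pair exists. Moreover, these elements generate $\cO_v^\times$, and $\cO_v^\times$ determines $v$. Lemma \ref{Coord} shows that $\sigma$ agrees with $\theta$ on them. So $\psi$ determines $v$, $\sigma$ and hence $r$. \qed

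\subsection{Proof of Corollaries \ref{Emb} and \ref{Iso}}
In Corollary \ref{Emb}, the valuation given by Theorem \ref{Main} satisfies $\m_v\subset k$. If $v$ were non-trivial, every element of $F$ would be a quotient of two elements of $\m_v$, and we would get $F=k$. So $v$ is trivial, and (b) is impossible. This proves Corollary \ref{Emb}.

For Corollary \ref{Iso} (i), apply Corollary \ref{Emb} to the isomorphism and to its inverse. We obtain embeddings $\sigma:F^i\to F'^i$, $\tau:F'^i\to F^i$ and admissible $r,r'$ such that $[\tau\sigma]^{rr'}$ and $[\sigma\tau]^{rr'}$ are the identity. By uniqueness, $\sigma$ and $\tau$ are mutually inverse. Moreover $\sigma(k^i)=k'^i$, since the non-zero elements of $k^i$ are those with trivial class.

For (ii), use (i) to identify $F^i/k^i$ with $F'^i/k'^i$, so that the isomorphism is $[z]\mapsto[z]^r$. We show that $F\subset F'$, and may assume that the characteristic is $p>0$. For $z\in F^\times$, both $[z]^r$ and some $[z]^{p^n}$ lie in $F'^\times/k'^\times$. Hence so does $[z]$, that is, $z\in cF'^\times$ for some $c\in k'^i$.

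Suppose $F\not\subset F'$. Then there is $x\in F\setminus k$ with $x\notin F'$ and $x^p\in F'$. Let $D$ be the $F'$-derivation of $F'(x)$ with $Dx=1$. The field $\kappa:=F'(x)\cap k'^i$ is finite over $k'$, because $F'(x)/k'$ is finitely generated. For $0\neq z\in F\cap F'(x)$, we have $Dz/z=Dc/c$ with $c\in\kappa$. So all the $Dz/z$ lie in the span of $\kappa\cdot D\kappa$, which has finite dimension over $k'$. But the elements
$$\frac{D(1-x^n)}{1-x^n}=-\frac{nx^{n-1}}{1-x^n},\qquad p\nmid n,$$
are linearly independent over $k'$, as their poles show. This is a contradiction.

By symmetry $F=F'$, and so $k=k'$. A discrete valuation of $F/k$ maps $F^\times/k^\times$ onto $\Z$, whence $r\Z=\Z$ and $r=\pm1$. Uniqueness follows from (i). \qed

\section{Proof of Proposition \ref{One}}\label{Arith}

\noindent We return to the notation of Section \ref{Milnor}, so that $l=\overline\Q$. Let $E$ be the curve field containing $\psi(F^\times)$. Since $F^\times$ is not torsion, $F$ contains a field $k$ isomorphic to $\Q$ or to some $\mathbb F_q(t)$. The kernel of $\phi$ on $k^\times$ is finite.

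\subsection{Step 1: locating the constants}
We first show that $\psi(k^\times)=1$. All the symbols $\{\phi(a),\phi(b)\}$ with $a,b\in k^\times$ vanish. If $\psi(k^\times)\neq1$, Lemma \ref{Tame} (iii) shows that $\psi$ has finite kernel on $k^\times$, so $\psi(k^\times)$ has infinite rank.

As $F'$ is finitely generated, $l\cdot(F'\cap E)$ is the function field of a smooth projective curve $C/l$, and $\phi$ takes its values in $l(C)^\times\otimes\Q$. Choose $A,B\in l(C)^\times$ which represent elements of $\phi(k^\times)$ and are multiplicatively independent modulo $l^\times$. By the theorem of Ihara, Serre and Tate \cite{Lang}, an irreducible curve in $\mathbb G_{m,l}^2$ with infinitely many torsion points is a translate of a subtorus. So there are only finitely many points of $C$ at which $A$ and $B$ are both roots of unity. Let $S$ consist of these points and of the zeros and poles of $A$ and $B$. By Lemma \ref{Tame} (i), the divisor of every element of $\phi(k^\times)$ is supported on $S$. Thus $\psi(k^\times)$ has finite rank, a contradiction.

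Next, $K:=\ker\psi\cup\{0\}$ is a subfield of $F$ containing $k$. By (\ref{const}), we only have to check that $\psi(1-y)=1$ when $y\neq1$ is a root of unity. This follows from Lemma \ref{Tame} (iii), since $K_2(k(y))$ is torsion and $1\neq\phi(k^\times)\subset l^\times/\mu$.

\subsection{Step 2: specializing}
Let $w$ be a non-trivial valuation of $E$, trivial on $l$, with value group $\Q$. Let $f:F^\times\to E^\times/\mu(1+\m_w)$ be induced by $\phi$. We check that Lemma \ref{Val} applies to $f$ and $W=l^\times/\mu=\ker w$.

Let $y\in F^\times$ satisfy $w(f(y))\neq0$. By Lemma \ref{Tame} (i), $f(1-y)=f(y)^a$ with $a\in\Q$. Choose $b\in k$ with $b,1-b$ multiplicatively independent, and a linear form $\beta$ with $\beta(f(b))=1$ and $\beta(f(1-b))=2$. By Lemma \ref{Tame} (i), the morphism $(w\circ f,\beta\circ f):F^\times\to\Q^2$ satisfies the assumption of Lemma \ref{Flat}. That lemma, applied to $b$ and $y$, gives $a\in\{0,1\}$, as required.

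We obtain a valuation $v_w$ of $F$ such that
$$f(1+\m_{v_w})=1,\qquad w(\phi(\cO_{v_w}^\times))=0.$$
It is trivial on $k$, because $f$ has finite kernel on $k^\times$.

Now fix $x\in F\setminus K$. Choose representatives $X,X'\in E^\times$ of $\phi(x),\phi(1-x)$, and let $C_x\subset\mathbb G_{m,l}^2$ be the irreducible curve with generic point $(X,X')$. We claim that
\begin{equation}\label{points}
\text{for all but finitely many $b\in k$, a point of $C_x(l)$ represents $(\phi(b),\phi(1-b))$.}
\end{equation}
Indeed, let $b\neq b'$ be in $k\setminus\{0,1\}$. Since $(x-b)/(x-b')\notin K$, there is $w$ such that $v_w(x-b)\neq v_w(x-b')$. As $v_w(b-b')=0$, one of these two values is positive, say $v_w(x-b)>0$. Then $x/b$ and $(1-x)/(1-b)$ lie in $1+\m_{v_w}$. So $X,X'$ are $w$-units, and their residues form the required point. Hence (\ref{points}) fails for at most one $b\in k\setminus\{0,1\}$.

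It follows that $x$ is curved. Indeed, if $X^mX'^n\in l^\times$, then (\ref{points}) shows that $b^m(1-b)^n$ takes finitely many values as $b$ runs through $k\setminus\{0,1\}$. So $m=n=0$.

\subsection{Step 3: passing to an ultrapower}
Let $k^*,l^*$ be the ultrapowers of $k,l$ along a non-principal ultrafilter on $\mathbb N$. Let $h$ be the absolute logarithmic Weil height. For $j=0,1$, let $l_j\subset l^*$ be the set of classes of sequences $(\alpha_n)$ with $h(\alpha_n)=O(n^j)$. The height of a sum, of a product, of an inverse, or of a root of a monic polynomial of fixed degree, is bounded by an affine function of the heights of the data. So $l_0\subset l_1$ are algebraically closed subfields of $l^*$.

The field $l_0$ contains $l$ and the classes of all sequences of roots of unity. Thus $\phi:k^\times\to l^\times/\mu$ induces a group morphism
$$\psi^*:(k^*)^\times\to(l^*)^\times/l_0^\times,$$
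which does not depend on $x$ and is trivial on $k^\times$. For $b\in k^*\setminus k$, (\ref{points}) shows that $(\psi^*(b),\psi^*(1-b))$ is represented by a point of $C_x(l^*)$. Hence $\psi^*$ is a Steinberg morphism. If $\psi^*(b)\neq1$, this point is generic over $l_0$. In that case $b$ is curved for $\psi^*$, because no non-trivial monomial is constant on $C_x$.

Let $a\in k^\times$ be of infinite order, so that $h(\phi(a))>0$ by Kronecker's theorem. Put $b=(a^n)_n$ and $b'=(a^{n^2})_n$. Then $\psi^*(b)$ is represented by an element of $l_1\setminus l_0$, and $\psi^*(b')$ by an element of $l^*\setminus l_1$. So $b,b'$ are curved and $b\perp b'$. Proposition \ref{Gen} (i), applied to $\psi^*$, gives $s=m/n\in\Q^\times$, independent of $x$, such that $[\theta(b)]=\psi^*(b)^s$.

Now $\theta(b)$ and $\theta(x)$ are the values, at generic points, of the same rational map $\theta$ from $C_x$ to $\mathbb P^1$. So $\theta^n/T_1^m$ is a non-zero constant on $C_x\otimes_ll_0$, hence on $C_x$. We have proved that
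\begin{equation}\label{power}
\theta(x)\in E^\times\quad\text{and}\quad[\theta(x)]=\psi(x)^s\qquad\text{for every }x\in F\setminus K.
\end{equation}

\subsection{Step 4: constructing the embedding}
Let $x,y\in F\setminus K$ be such that $1,\theta(x),\theta(y)$ are linearly independent over $l$. Then $x/y$ and $(1-x)/(1-y)$ are not in $K$. By (\ref{S3}) and (\ref{power}), the computation (\ref{two}) applies and gives $\theta(x/y)=\theta(x)/\theta(y)$.

Fix $w$ as in Step 2 such that the morphism $d:=-s\,w\circ\psi:F^\times\to\Q$ is non-zero. The linear independence above holds whenever $d(x)>\max(0,d(y))$. Writing $x=uy$, we get
$$\theta(uy)=\theta(u)\theta(y)\qquad\text{if }y\notin K,\ d(u)>0,\ d(uy)>0.$$
So $\theta$ is multiplicative on the semigroup $\{d>0\}$, which generates $F^\times$. It therefore extends from this semigroup to a group morphism $\sigma:F^\times\to E^\times$, with $[\sigma]=\psi^s$. Taking $d(u)$ large in the last formula shows that $\sigma=\theta$ on $F\setminus K$. By (\ref{S3}), we then have $\sigma(a-b)=\sigma(a)-\sigma(b)$ whenever $a/b\notin K$.

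For arbitrary $a\neq b$ in $F^\times$, choose $u$ with $d(u)$ large. Then $\sigma(u-b)=\sigma(u)-\sigma(b)$, so $d(u-b)=d(u)$. Applying $\sigma$ to $a-u=(a-b)-(u-b)$ gives again $\sigma(a-b)=\sigma(a)-\sigma(b)$. In particular $\sigma(-1)=-1$, and $\sigma$ is a field embedding. By Lemma \ref{Coord} it maps $F\setminus K$, hence $F$, into $F'$. This proves Proposition \ref{One}, with $r=1/s$. \qed

\section{Rigid elements and valuations}\label{Rigid}

\noindent Let $F$ be a field and let $f:F^\times\to A$ be a group morphism to a $\Q$-vector space, written multiplicatively. The two lemmas below are known. The first is the torsion-free case of the construction of valuations from rigid elements, due to Ware \cite{Ware} and to Arason, Elman and Jacob \cite{AEJ}. The second is the key step in the theory of commuting pairs of Bogomolov and Tschinkel \cite{BTC}; see \cite[Thm. 3.1]{Topaz} for rational coefficients. We include proofs, adapted from their methods, so that the proof of Theorem \ref{Main} is self-contained.

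\begin{lemm}\label{Val}
Let $W\subset A$ be a subspace such that $f(1-y)\in\{1,f(y)\}$ whenever $f(y)\notin W$. Then there is a valuation $v$ of $F$ with $f(1+\m_v)=1$ and $f(\cO_v^\times)\subset W$.
\end{lemm}

\begin{proof}
Put $T=\ker f$, $G=f^{-1}(W)$ and $N=\{y\in F^\times\setminus G\mid 1-y\in T\}$. Note that $-1\in T$ and that $F^\times/G$ is torsion-free. If $a/b\notin G$, then $f(a+b)\in\{f(a),f(b)\}$. For $y\in F^\times\setminus G$, exactly one of $y,1/y$ lies in $N$. Also $N=-N$: if $y\in N$ and $-y\notin N$, then $f(1-y^2)=f(y)\notin\{1,f(y^2)\}$.

Let $x,y\in N$. From $1-xy=(1-x)+x(1-y)$ we get $f(1-xy)\in\{1,f(x)\}$, and likewise $f(1-xy)\in\{1,f(y)\}$. If $f(1-xy)\neq1$, then $f(x)=f(y)$. In that case $xy\notin G$ and $f(1-xy)=f(x)\notin\{1,f(xy)\}$, a contradiction. So $1-xy\in T$, and $xy\in N$ unless $xy\in G$.

Among three elements of $N$, some two have their product outside $G$, since $x^2=(xy)(xz)/(yz)$. Hence $NNN\subset NN$. Thus $M:=N\cup NN$ is closed under multiplication, and $1-M\subset T$. Put
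$$\cO:=\{a\in F\mid 1-aN\subset T\}.$$
Then $M\subset\cO$. The set $\cO$ consists of $0$, of $N$, and of the $g\in G$ with $gN\subset N$. So it contains $-1$ and is closed under multiplication.

If $a\in F\setminus\cO$, then $1/a\in M$. This is clear if $a\notin G$. If $a\in G$, there is $y\in N$ with $1/(ay)\in N$, and so $1/a\in NN$.

If $y\in N$, then $y/(y-1)\in N$, and hence $y/(1-y)\in N$. So for $a\in\cO$,
$$1-(1+a)y=(1-y)\Big(1-a\,\frac y{1-y}\Big)\in T.$$
Thus $1+\cO\subset\cO$, and it follows that $\cO$ is a valuation ring. Its units lie in $G$, and its non-zero non-units lie in $M$.
\end{proof}

\begin{lemm}\label{Flat}
Assume that $f(z),f(1-z)$ are linearly dependent for every $z\neq0,1$. If $f(x),f(y)$ are linearly independent, then $f(1-x)\in\{1,f(x)\}$ or $f(1-y)\in\{1,f(y)\}$.
\end{lemm}

\begin{proof}
Suppose not. After composing with a projection, we may assume that $A=\Q^2$, written additively, and that
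$$f(x)=(1,0),\quad f(1-x)=(a,0),\quad f(y)=(0,1),\quad f(1-y)=(0,b),\qquad a,b\notin\{0,1\}.$$
Define $g:F^\times\to\mathbb P^2(\Q)$ by $g(z)=(1:f(z))$. Then $g(-z)=g(z)$, and $g(z),g(z'),g(z+z')$ are collinear whenever they are defined. Let $\Lambda\subset\Q^3$ be the lattice with basis
$$e_0=(1,0,0),\qquad e_1=\tfrac a{a-1}(1,1,0),\qquad e_2=\tfrac b{b-1}(1,0,1).$$
Let $\lambda:\Lambda\to F$ be the additive map sending $e_0,e_1,e_2$ to $1,x,y$. Call $n\in\Lambda$ \emph{good} if $\lambda(n)\neq0$ and $g(\lambda(n))=\Q n$. The opposite of a good vector is good, and $e_0,e_1,e_2,e_0-e_1,e_0-e_2$ are good.

If $n=n_1+n_2=n_3+n_4$, where the $n_j$ are good and span $\Q^3$, then $n$ is good. Indeed, $\langle n_1,n_2\rangle$ and $\langle n_3,n_4\rangle$ are then distinct planes meeting in $\Q n$. We have $\lambda(n)\neq0$ because $g(\lambda(n_1))\neq g(\lambda(n_2))$, and $g(\lambda(n))$ lies in both planes by collinearity.

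Call a basis $(i,j,n)$ of $\Lambda$ good if its three vectors and their three differences are good. By the rule just proved, it is enough to check two of the differences, since $j+(-n)=(j-i)+(i-n)$. So $(e_0,e_1,e_2)$ is good. If $(i,j,n)$ is good, the identities
$$(n-i)-j=(n-j)-i,\qquad(n-j)+i=n+(i-j),\qquad n+i=(n+i-j)+j$$
show in turn that $n-i-j$, $n+i-j$ and $n+i$ are good. Hence $(i,j,n\pm i)$ are good bases.

These moves and the permutations generate $\mathrm{GL}_3(\Z)$, so every primitive vector of $\Lambda$ is good. But $\Lambda$ contains a primitive vector with first coordinate $0$, and such a vector cannot be good.
\end{proof}

\end{document}
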